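# The volume and shape of large finite clusters for random interlacements and the Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the vacant set of random interlacements, or the excursion set of the Gaussian free field, on $\mathbb Z^d$, $d\ge3$, at any non-critical level. We prove that the cluster of the origin is finite and has at least $n$ points with probability $\exp\{-(\Phi+o(1))n^{(d-2)/d}\}$, and we identify $\Phi$. The same formula holds in both phases. The conditioned cluster is asymptotically a Euclidean ball with a radial density profile. We deduce the exact asymptotic size of the largest subcritical component of the vacant set of random walk on a torus.

## 1. Introduction

Let $d\ge3$ and $\gamma=(d-2)/d$. Let $g$ be the Green function of simple random walk on $\mathbb Z^d$. We treat two random sets $\omega^s\subset\mathbb Z^d$, both decreasing in a level $s$.

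* **RI.** For $s\ge0$, $\omega^s$ is the vacant set $\mathcal V^u$ of random interlacements [S1] at intensity $u=s^2$. The critical level is $s_*=\sqrt{u_*}$.
* **GFF.** Let $\varphi$ be the centred Gaussian field with covariance $g$. For $s\in\mathbb R$, $\omega^s=\{\varphi\ge h\}$ with $h=\sqrt2\,s$. The critical level is $s_*=h_*/\sqrt2$.

Let $\mathcal C=\mathcal C^s$ be the cluster of the origin and $\theta(s)=\mathbb P[|\mathcal C^s|=\infty]$. We study the event $\{n\le|\mathcal C|<\infty\}$.

### Previous results

For supercritical Bernoulli percolation, the cost of this event and the shape of the cluster are given by the Wulff construction [ACC, Ce]. For our two models, the best results I know of are the following.

* For the GFF, Panagiotis and Severo [PS, Cor. 1.4] proved the upper bound $e^{-cn^\gamma}$ for all $h\ne h_*$. They explicitly left the optimal constant open. Drewitz, Prévost and Rodriguez [DPR] gave a lower bound $e^{-Cn^\gamma}$ for $h>h_*$.
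* For RI, [DPR] note a similar lower bound, which they expect to have the right order in the subcritical phase. The available upper bounds come from the connectivity estimates of Goswami, Rodriguez and Shulzhenko [GRS2]. They give $e^{-cn^{1/d}}$ for $d\ge4$ and $e^{-cn^{1/3}/\log n}$ for $d=3$, so they miss this order.
* Exact capacity-order rates are known for certain monotone events in a prescribed box: disconnection [NS], macroscopic holes [S2], and an excess of disconnected points [S3]. Our event concerns a single cluster, is not confined to a box of side $O(n^{1/d})$, and is not monotone in the supercritical phase.
* On the torus, the largest vacant component of the walk is known to be at most polylogarithmic for $u>u_*$ [DGRST, Thm. 1.1].

### New results

For $t\ge0$ put $\vartheta(t)=\theta(s_*-t)$. In RI we set $\theta=1$ at negative levels. Let $B_r\subset\mathbb R^d$ be the centred Euclidean ball of radius $r$, and put
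$$D(w)=\frac1{2d}\int|\nabla w|^2,\qquad \kappa=\frac{d-2}2|B_1|.$$
Thus $\kappa r^{d-2}$ is the capacity of $B_r$ for the form $D$. Call $(r,w)$ *admissible* if $0\le w\in H^1_0(B_r)$ and $\int_{B_r}\vartheta(w)\ge1$. For $a>0$ define
$$\Phi(a)=\inf\big\{\kappa a^2r^{d-2}+D(w):\ (r,w)\text{ admissible}\big\}.\tag{1}$$
By Lemma 3, minimisers exist and are radial.

Put $N=n^{1/d}$ and $L=\lfloor N^{1/(10d^2)}\rfloor$. The *cell* $z\in\mathbb Z^d$ is $Q_z=(Lz+[0,L)^d)\cap\mathbb Z^d$. The rescaled density of the cluster is
$$\rho_n(x)=L^{-d}|\mathcal C\cap Q_z|\qquad\text{for }Nx\in Lz+[0,L)^d .$$
Note that $\int\rho_n=|\mathcal C|/n$. Define
$$\operatorname{dist}_n=\inf\Big\{\big\|\rho_n(y+\cdot)-\vartheta(w)1_{B_r}\big\|_{L^1}+\big|\{\rho_n(y+\cdot)>0\}\,\triangle\, B_r\big|\Big\},$$
where the infimum is over $y\in\mathbb R^d$ and minimisers $(r,w)$ of (1).

**Theorem 1.** *In either model let $s\neq s_*$ (with $s>0$ in RI), and let $a=|s-s_*|$.*

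*(i)* $\displaystyle\lim_{n\to\infty}n^{-\gamma}\log\mathbb P[n\le|\mathcal C|<\infty]=-\Phi(a)\in(-\infty,0)$.

*(ii) Conditionally on $n\le|\mathcal C|<\infty$, $\operatorname{dist}_n\to0$ in probability.*

The rate is therefore $\Phi(|\sqrt u-\sqrt{u_*}|)$ for RI and $\Phi(|h-h_*|/\sqrt2)$ for the GFF, each with its own $\vartheta$. In particular it is exactly symmetric about $s_*$. We do not assume $\theta(s_*)=0$, and we do not claim that the minimiser is unique.

**Corollary 2.** *Let $u>u_*$. Run simple random walk on $(\mathbb Z/M\mathbb Z)^d$ from a uniform point for $uM^d$ steps. Let $\mathcal C_{\max}$ be the largest component of the unvisited set. Then, as $M\to\infty$,*
$$\frac{|\mathcal C_{\max}|}{(\log M)^{d/(d-2)}}\longrightarrow\Big(\frac d{\Phi(\sqrt u-\sqrt{u_*})}\Big)^{d/(d-2)}\quad\text{in probability.}$$

### Method

The starting point is the "harmonic humpback" tilt that Goswami, Rodriguez and Shulzhenko [GRS1] introduced for the two-point function. It is a non-monotone change of measure that places a supercritical core inside a subcritical shell. In Section 3 we use it with a macroscopic core whose interior profile is optimised.

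The main new work is to show that no other strategy is cheaper. Section 4 shows that, outside an event of probability about $e^{-E}$, the configuration looks locally like a tilted one, with a profile of energy at most $E$. Section 5 cuts this profile along the cluster and symmetrises the two pieces.

Other borrowed ideas are the occupation-time rate function [LS2], conditioning on excursion endpoints (as in [AP]), splitting white noise off the GFF (as in [DGRS]), Maurey's empirical method [Pi], and the use of isocapacitary stability to identify a shape [S2].

## 2. Preliminaries

On $\mathbb Z^d$ we use the sup-norm. Let
$$\Delta f(x)=\frac1{2d}\sum_{y\sim x}(f(y)-f(x)),\qquad \mathcal E(f)=\frac1{2d}\sum_{\text{edges }\{x,y\}}(f(x)-f(y))^2 .$$
Let $\mathcal H$ be the space of finite-energy functions vanishing at infinity. It is a Hilbert space for $\mathcal E$, with reproducing kernel $g$. In RI, trajectories have independent mean-one exponential holding times, and $\ell_x$ is the total occupation time of $x$.

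Constants $c,C$ do not depend on $n$. A quantity is *negligible* if it is $O(N^{-k})$ for every $k$.

### Percolation inputs

For every $\varepsilon>0$ there are $c,C$ such that the following hold for all $j\ge1$.

**(I1)** If $|t-s_*|\ge\varepsilon$, then $\mathbb P[j\le\operatorname{diam}\mathcal C^t<\infty]\le Ce^{-j^c}$.

**(I2)** If $t\le s_*-\varepsilon$, then with probability at least $1-Ce^{-j^c}$ any two clusters of $\omega^t\cap[-j,j]^d$ of diameter at least $j/10$ are connected in $\omega^t\cap[-2j,2j]^d$.

For the GFF see [DGRS, Thm. 1.1 and Cor. 1.2]. For RI see [DGRST, Thm. 1.2] and [GRS2, Thm. 1.1].

Let $\theta_j(t)$ be the probability that $0$ is connected to distance $j$ in $\omega^t$. These functions are continuous and non-increasing in $t$, and they decrease to $\theta$. Hence $\theta$ is left-continuous. By (I1) the convergence is uniform on $t\le s_*-\varepsilon$, so $\theta$ is continuous on $(-\infty,s_*]$. It follows that $\vartheta$ and
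$$\Theta(t):=\theta(t\wedge s_*)=\vartheta((s_*-t)_+)$$
are monotone, bounded and uniformly continuous. By monotonicity we also get
$$\limsup_{j\to\infty}\ \sup_t\,\big(\theta_j(t)-\Theta(t)\big)\le0.\tag2$$

### The variational problem

**Lemma 3.** *The function $\Phi$ is positive, finite and continuous, and the infimum in (1) is attained. Every minimiser satisfies $\int_{B_r}\vartheta(w)=1$, and $w$ is radial and non-increasing.*

*Proof.* Since $\vartheta>0$ on $(0,\infty)$, admissible pairs exist, by dilation. They all satisfy $|B_r|\ge1$, so $\Phi>0$. Continuity follows from $\Phi(a)\le\Phi(a')\le(a'/a)^2\Phi(a)$ for $a<a'$. Along a minimising sequence $r$ and $D(w)$ are bounded, so Rellich's theorem gives a minimiser. If its constraint were strict, shrinking it would lower the cost.

Let $w^*$ be the symmetric decreasing rearrangement of a minimiser $w\ne0$. By the Pólya–Szegő inequality, $(r,w^*)$ is a minimiser and $D(w^*)=D(w)$. Adding a non-negative test function preserves admissibility, so $w^*$ is superharmonic in $B_r$. Being radial, it is then positive in $B_r$, and $\nabla w^*\ne0$ a.e. on $\{0<w^*<\sup w^*\}$. Under this condition, equality in Pólya–Szegő forces $w$ to be a translate of $w^*$ [BZ]. Both vanish outside $B_r$, so $w=w^*$. ∎

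### Traces and shifts

Let $K=K_z=(Lz+[-20L,20L]^d)\cap\mathbb Z^d$. For $x,y\in K$, let $p(x,y)$ be the probability that the discrete-time walk from $x$ first returns to $K$ at $y$. Let $e(x)=1-\sum_yp(x,y)$ be the equilibrium measure.

The *trace* of a trajectory is the sequence $\mathbf x=(x_1,\dots,x_k)$ of its successive visits to $K$. In RI at level $t$, the traces form a Poisson process of intensity $t^2\nu$, where
$$\nu(\mathbf x)=e(x_1)\,p(x_1,x_2)\cdots p(x_{k-1},x_k)\,e(x_k).\tag3$$
The total mass of $\nu$ is $\operatorname{cap}K\asymp L^{d-2}$. Put $\pi=\nu/\operatorname{cap}K$. We use two standard facts [LL, Ch. 6].

**(W1)** Under $\pi$, $k/L^2$ has a uniform exponential tail. Indeed, the expected number of visits to $K$ from any point is at most $CL^2$.

**(W2)** Non-zero values of $e$ are at least $c/L$, and non-zero values of $p$ are at least $cL^{-d}$. The first bound is gambler's ruin. For the second, if $p(x,y)>0$ and $x\not\sim y$, both points lie on the boundary of $K$. The walk from $x$ reaches distance $CL$ before returning with probability at least $c/L$. It then enters $K$ at $y$ with probability at least $c\,e(y)/\operatorname{cap}K$.

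For the GFF put $\chi=\varphi/\sqrt2$, so that $\omega^t=\{\chi\ge t\}$. Since $0\le-\Delta\le2$, the covariance of $\chi$ is at least $\frac14\mathrm{Id}$. If $X$ is a Gaussian vector with covariance at least $\frac18\mathrm{Id}$ and $\|v\|_2\le1$, the Cauchy–Schwarz inequality gives, for every Borel set $G$,
$$\mathbb P[X+v\in G]\le e^4\,\mathbb P[X\in G]^{1/2}.\tag4$$

### Typical cells

Fix $\varepsilon\in(0,1)$ and a set $\omega\subset\mathbb Z^d$. A point is *long* if it is connected in $\omega$ to a point at distance $L$. The *neighbours* of a cell $z$ are the cells $z'$ with $|z-z'|\le1$, including $z$ itself. We call $z$ *$t$-typical* if the following two conditions hold.

**(T1)** $Q_z$ has at most $(\Theta(t)+\varepsilon)L^d$ long points, and has none if $t\ge s_*+\varepsilon$.

**(T2)** If $t\le s_*-\varepsilon$, then $Q_z$ has at least $(\theta(t)-\varepsilon)L^d$ long points, every neighbour of $z$ contains a long point, and all long points in the neighbours of $z$ are connected to each other in $\omega\cap K_z$.

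This property depends only on $\omega\cap K_z$, and it becomes weaker as $\varepsilon$ grows. For a function $f$, write $\bar f_z$ for its average over $Q_z$.

**Lemma 4.** *The probability that $z$ is not $t$-typical for $\omega^t$ is negligible. In RI, so is the probability that $|\bar\ell_z^{1/2}-t|>\varepsilon$ at level $t$. The bounds are uniform over $t\in\mathbb R$ for the GFF, and over bounded sets of $t$ for RI.*

*Proof.* Let $j=\lfloor L^{1/(4d)}\rfloor$, and let $X$ count the points of $Q_z$ connected to distance $j$. We claim that, for each fixed $\delta>0$ and outside an event of negligible probability,
$$\theta_j(t+\delta)-\delta\le L^{-d}X\le\theta_j(t-\delta)+\delta.\tag5$$
In RI we read $\theta_j=1$ at negative levels.

For RI, split the trajectories hitting $K_z$ into $\lceil L^{d-2}\rceil$ i.i.d. Poisson groups of bounded mean size. By (W1), resampling one group changes $X$ by a variable whose $q$-th moment norm is at most $C_qj^dL^2$, for every $q\geq 2$. Burkholder's inequality for the Doob martingale gives
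$$\|X-\mathbb EX\|_q\le C_qj^dL^{d/2+1}\le C_qL^{d-1/4}.$$
This proves (5). The same argument applies to $L^d\bar\ell_z$, whose mean is $t^2L^d$.

For the GFF, let $m_x$ be the maximum, over paths from $x$ to distance $j$, of the minimum of $\chi$ on the path. Then $X=\sum_{x\in Q_z}1\{m_x\ge t\}$. Bound the indicator above and below by $\delta^{-1}$-Lipschitz functions with values in $[0,1]$ that agree with it outside $[t-\delta,t+\delta]$. The resulting sums are $C\delta^{-1}(jL)^{d/2}$-Lipschitz functions of $\chi|_{K_z}$ in the Euclidean norm. The covariance of $\chi|_{K_z}$ has operator norm at most $CL^2$. Gaussian concentration gives (5).

Now take $\delta$ small. Every long point is counted by $X$, so (2), (5) and (I1) give (T1). If $t\le s_*-\varepsilon$, then by (I1), up to negligible probability, every point counted by $X$ lies in an infinite cluster and is therefore long. Since $\theta(t)\ge\vartheta(\varepsilon)>0$, applying (5) to the neighbours of $z$ gives the first two parts of (T2). The last part is (I2) at scale $10L$. ∎

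## 3. The lower bound

**The profile.** Fix $\eta>0$. Dilate a minimiser slightly, then truncate it and approximate it in $H_0^1$. This gives $r$ and $0\le w\in C_c^\infty(B_r)$ with
$$\int_{B_r}\vartheta(w)>1,\qquad \kappa a^2r^{d-2}+D(w)<\Phi(a)+\eta .$$
In RI we may also require $\max w<s_*$, because $\vartheta$ is continuous and equals $1$ on $[s_*,\infty)$.

Choose $r_1<r_2<r$ such that $\operatorname{supp}w\subset B_{r_1}$ and $\int_{B_{r_1}}\vartheta(w)>1$. Choose $\xi\in C_c^\infty(B_r)$ equal to $-1$ on $B_{r_1}$ and to $1$ near $\partial B_{r_2}$. For $r_3>r$, define a Lipschitz, piecewise smooth function $F$ by
$$F=s_*-w+\varepsilon\xi\ \text{ in }B_r,\qquad F\text{ harmonic in }B_{r_3}\setminus\bar B_r,\qquad F=s\ \text{ outside }B_{r_3}.$$
Take $r_3$ large and $\varepsilon$ small, so that
$$D(F)<\Phi(a)+2\eta,\qquad\int_{B_{r_1}}(\vartheta(w)-\varepsilon)>1,\tag6$$
and, in RI, $\min F>0$. Put $f(x)=F(x/N)$ and $t_z=f(Lz)$. Then $N^{2-d}\mathcal E(f)\to D(F)$.

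**The tilt.** For the GFF, let $\tilde{\mathbb P}$ be the law of $\chi+s-f$. For RI, let
$$d\tilde{\mathbb P}/d\mathbb P=\exp\Big\{-\sum_x\frac{\Delta f(x)}{f(x)}\,\ell_x\Big\}.$$
This is a probability measure. Under it, the discrete skeletons of the trajectories form the interlacement of intensity one for the conductances $f(x)f(y)/2d$; see [LS1, §2] and [GRS1, §§4–5]. In both models the relative entropy is $H(\tilde{\mathbb P}|\mathbb P)=\mathcal E(f)$, by the same references or by the Cameron–Martin formula.

**Lemma 5.** *For large $n$, every cell $z$ and every set $G$ of configurations in $K_z$,*
$$\tilde{\mathbb P}[\omega^s\cap K_z\in G]\le C\,\mathbb P[\omega^{t_z}\cap K_z\in G]^{1/2}.$$

*Proof.* For the GFF this is (4), since $|f-t_z|\le CL/N$ on $K_z$.

For RI, the tilted traces form a Poisson process with intensity
$$\tilde\nu(\mathbf x)=\mu(x_1)\tilde e(x_1)\tilde p(x_1,x_2)\cdots\tilde p(x_{k-1},x_k)\tilde e(x_k).$$
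Here $\tilde p$ and $\tilde e$ are the return and escape probabilities of the tilted walk, and $\mu(x)=\sum_{y\sim x}f(x)f(y)/2d=t_z^2(1+O(L/N))$.

The step distributions of the tilted and simple walks differ by $O(1/N)$. So the two walks can be coupled for $\lfloor\sqrt N\rfloor$ steps with failure probability $O(N^{-1/2})$. The conductances are bounded above and below, so both $k$-step kernels are at most $Ck^{-d/2}$ (Nash's bound, [Ba, Ch. 4]). Each walk therefore visits $K_z$ after time $\sqrt N$ with probability at most $CL^dN^{-1/4}$.

Hence $\tilde p-p$ and $\tilde e-e$ are $O(L^dN^{-1/4})$. The tilted and untilted quantities vanish at the same places. By (W2), with $\delta=CL^{2d}N^{-1/4}$,
$$\Big|\frac{\tilde\nu(\mathbf x)}{t_z^2\nu(\mathbf x)}-1\Big|\le e^{\delta(k+2)}-1 .$$
The likelihood ratio of the two Poisson processes has second moment
$$\exp\Big\{\sum_{\mathbf x}t_z^2\nu(\mathbf x)\Big(\frac{\tilde\nu(\mathbf x)}{t_z^2\nu(\mathbf x)}-1\Big)^2\Big\}\le\exp\{CL^{d-2}\delta^2L^4\}\le C,$$
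by (W1) and the choice of $L$. Apply Cauchy–Schwarz. ∎

**Conclusion.** By Lemmas 4 and 5, with $\tilde{\mathbb P}$-probability tending to one, every cell meeting $B_{rN}$ is $t_z$-typical. Assume this occurs.

The cells with $Lz\in B_{r_1N}$ form a connected set and have $t_z\le s_*-\varepsilon$. By (T2) their long points lie in one cluster. By (T2) and (6), this cluster has at least $N^d=n$ points. The cells within distance $1$ of $\partial B_{r_2N}$ have $t_z=s_*+\varepsilon$, so they contain no long point. The cluster is therefore finite.

Let $G_n$ be the event that a finite cluster with at least $n$ points meets $B_{rN}$. We have shown that $\tilde{\mathbb P}[G_n]\to1$. The standard entropy inequality
$$\log\mathbb P[G_n]\ge\log\tilde{\mathbb P}[G_n]-\frac{H(\tilde{\mathbb P}|\mathbb P)+1/e}{\tilde{\mathbb P}[G_n]}$$
gives $\log\mathbb P[G_n]\ge-(D(F)+o(1))N^{d-2}$. By translation invariance, $\mathbb P[G_n]\le CN^d\,\mathbb P[n\le|\mathcal C|<\infty]$. Letting $\eta\downarrow0$, we obtain
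$$\liminf_n n^{-\gamma}\log\mathbb P[n\le|\mathcal C|<\infty]\ge-\Phi(a).\tag7$$

## 4. Existence of a profile

By (I1), fix $A_0$ so large that, for the set of cells $\Lambda=\{z:|z|\le N^{A_0}\}$ and for large $n$,
$$\mathbb P[\mathcal C\text{ is finite and meets a cell outside }\Lambda]\le e^{-N^d}.\tag8$$

Given $f\in s+\mathcal H$, call a cell $z\in\Lambda$ *good* if there is a level $t_z$ such that $z$ is $t_z$-typical for $\omega^s$ and $|f-t_z|\le\varepsilon$ on $K_z$. Otherwise call it *bad*. Let $\mathcal G_n(b,\varepsilon)$ be the event that there is $f\in s+\mathcal H$ with $\mathcal E(f)\le bN^{d-2}$ for which at most $N^{d-3/2}$ cells are bad.

**Proposition 6.** *For all $b>0$ and $\varepsilon\in(0,1)$,*
$$\limsup_nN^{2-d}\log\mathbb P[\mathcal G_n(b,\varepsilon)^c]\le-b.$$

Write $E=bN^{d-2}$. We use two elementary facts. First, Cauchy–Schwarz along paths and the bounded overlap of the boxes $K_z$ give
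$$\sum_z\big(\operatorname{osc}_{K_z}f\big)^2\le CL\,\mathcal E(f).\tag9$$

The second is a **counting bound**. Suppose events indexed by $\Lambda$ are split into at most $CN^{1/10}$ classes. Suppose that within each class they are conditionally independent given some σ-field, with uniformly negligible conditional probabilities. For large $n$, a union bound shows that $j$ or more events occur in a given class with probability at most $e^{-j}$. Take $j=\lceil N^{d-2}\log N\rceil$. Then only $o(N^{d-3/2})$ events occur in total, outside an event of probability $o(e^{-E})$.

### 4.1 Proof for the GFF

On the finite set $\bigcup_{z\in\Lambda}K_z$, write $\chi=\chi'+Z$. Here $Z$ has i.i.d. $\mathcal N(0,1/8)$ coordinates and $\chi'$ is an independent centred Gaussian vector. Let $\mathcal T=L^{-d}\mathbb Z\cap[-N^d,N^d]$, and put
$$q_{z,t}(\psi)=\mathbb P_Z\big[z\text{ is not $t$-typical for }\{\psi+Z\ge t\}\big].$$
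By Lemma 4, $q_n:=\sum_{z\in\Lambda,\,t\in\mathcal T}\mathbb E[q_{z,t}(\chi')]$ is negligible. By Markov's inequality, the set $\mathcal A=\{\psi:\max_{z,t}q_{z,t}(\psi)\le2q_n\}$ contains $\chi'$ with probability at least $1/2$.

Borell's inequality [Bo] now gives the following. With probability at least $1-e^{-E}$, we have $\chi'=\psi-\zeta$, where $\psi\in\mathcal A$ and $\zeta$ has Cameron–Martin norm at most $\sqrt{2E}$. The covariance of $\chi'$ is at most $g/2$, so $\zeta$ extends to an element of $\mathcal H$ with $\mathcal E(\zeta)\le E$.

Condition on such a value of $\chi'$ and put $f=s+\zeta$. Then $\omega^s=\{\psi+Z\ge f\}$ and $|f|\le|s|+C\sqrt E$. By (9), all but $CL^{2d+1}E=o(N^{d-3/2})$ cells satisfy $\operatorname{osc}_{K_z}f\le L^{-d}$. For each such cell, choose $t_z\in\mathcal T$ with $|f-t_z|\le2L^{-d}$ on $K_z$.

By (4) applied to $Z$, such a cell fails to be $t_z$-typical for $\omega^s$ with conditional probability at most $Cq_n^{1/2}$. These failures are conditionally independent for disjoint boxes $K_z$. The counting bound completes the proof. ∎

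### 4.2 Proof for RI

Put $T=s+s_*+1$ and $\sigma_z=T\wedge\bar\ell_z^{1/2}$. We first show that most cells are typical at a level near $\sigma_z$. We then fit a function of low energy to the values $\sigma_z$.

**Step 1: local equilibrium.** Let $G_z$ be the event that $z$ is $t$-typical for some $t\in[0,T]$ with $|t-\sigma_z|\le\varepsilon$. Let $G_z'\subset G_z$ be the event that $Q_z$ has no long point and $\sigma_z=T$. Both are determined by the occupation times in $K_z$, and $G_z'$ is increasing in them. By Lemma 4, $G_z^c$ is negligible uniformly over levels in $[0,T+2]$, and $(G'_z)^c$ is negligible uniformly over levels in $[T+1,T+2]$.

Let $U_z$ be the box of radius $R=L^d$ concentric with $K_z$. Split $\Lambda$ into at most $CL^{d^2}\le CN^{1/10}$ classes, so that within a class the boxes $U_z$, enlarged by their outer boundaries, are disjoint. Fix a class.

An *excursion* is a maximal stretch of a trajectory inside some $U_z$ of the class that visits $K_z$. Erase all excursions, keeping the places where they occurred and the sites $\alpha,\beta\notin U_z$ visited just before and just after each one. Condition on what remains. Path weights factorise, so the excursions are conditionally independent. Each is a walk from $\alpha$ to $\beta$ through $U_z$, conditioned to visit $K_z$.

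We bound the law of the trace of one excursion, dropping the index $z$. For $x,y\in K$, define:

* $h(x,\beta)$, the probability that the walk from $x$ exits $U$ at $\beta$;
* $q(x,\beta)$, the probability that it does so without returning to $K$;
* $p_U(x,y)\le p(x,y)$, the probability that it first returns to $K$ at $y$, before exiting $U$.

The function $h(\cdot,\beta)$ is positive and harmonic in $U$. Harnack's inequality and the gradient estimate [LL, §6.3] give $h(x,\beta)=h_\beta(1+O(L/R))$ for $x\in K$, where $h_\beta$ is the value at the centre. Also $1-\sum_yp_U(x,y)=e(x)+O(L/R)$. Hence
$$q(x,\beta)=h(x,\beta)-\sum_yp_U(x,y)h(y,\beta)=h_\beta\,e(x)\big(1+O(L^2/R)\big).$$
The last step uses (W2) when $x$ is on the boundary of $K$. For other $x$, both sides vanish.

The excursions with trace $\mathbf x$ have total weight $q(x_1,\alpha)\prod_ip_U(x_i,x_{i+1})\,q(x_k,\beta)$, by reversing the initial piece. The weight of all excursions is
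$$\sum_xq(x,\alpha)h(x,\beta)=h_\alpha h_\beta\operatorname{cap}K\,\big(1+O(L^2/R)\big).$$
Comparing with (3), the conditional law of the trace is at most $(1+CL^{2-d})\pi$.

Suppose there are $j$ excursions in $U$, and let $j_0=\lceil(T+1)^2\operatorname{cap}K\rceil$. If $j\le j_0$, their traces have joint law at most $C\pi^{\otimes j}$. At level $(j/\operatorname{cap}K)^{1/2}\le T+2$, the interlacement has exactly $j$ traces with probability at least $c(j+1)^{-1/2}$, and they then have law $\pi^{\otimes j}$. In both settings the holding times are independent exponentials. So $G_z^c$ has negligible conditional probability. If $j>j_0$, apply the same comparison to the first $j_0$ excursions and the increasing event $G'_z$.

By the counting bound, outside an event of probability $o(e^{-E})$,
$$G_z\text{ holds for all but }o(N^{d-3/2})\text{ cells of }\Lambda.\tag{10}$$

**Step 2: a Chernoff bound.** Let $\|f\|_z=(L^{-d}\sum_{Q_z}f^2)^{1/2}$. We claim that, for any finite set $S$ of cells and any closed intervals $J_z\subset[0,\infty)$,
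$$\mathbb P\big[\bar\ell_z^{1/2}\in J_z\ \forall z\in S\big]\le\exp\Big(-\inf\{\mathcal E(f):0\le f\in s+\mathcal H,\ \|f\|_z\in J_z\ \forall z\in S\}\Big).\tag{11}$$

For finitely supported $V$, let $\Psi(V)=\sup_{f\in s+\mathcal H}\{\langle V,f^2\rangle-\mathcal E(f)\}$. Replacing $f$ by $|f|$ does not decrease this functional. We first show that
$$\log\mathbb E\,e^{\langle V,\ell\rangle}\le\Psi(V).\tag{12}$$

Assume $\Psi(V)<\infty$. By scaling, $\langle V,\zeta^2\rangle\le\mathcal E(\zeta)$ for all $\zeta\in\mathcal H$. Let $W=\tau V$ with $\tau\in(0,1)$. The functional defining $\Psi(W)$ is then strictly concave and coercive. Its unique maximiser $f$ is non-negative and solves $\Delta f+Wf=0$. Hence $f-s=\sum_yg(\cdot,y)W(y)f(y)$ and $\Psi(W)=s\langle W,f\rangle$.

For the continuous-time walk $X$, the process $f(X_t)\exp\int_0^tW(X_{t'})dt'$ is a non-negative local martingale, and $f(X_t)\to s$. So $E_x\exp\int_0^\infty W(X_t)dt\le f(x)/s$. Let $e_W$ be the equilibrium measure of the support of $W$. The exponential formula for Poisson processes gives
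$$\log\mathbb E\,e^{\langle W,\ell\rangle}\le s^2\langle e_W,f/s-1\rangle=s\langle W,f\rangle=\Psi(W)\le\tau\Psi(V).$$
Letting $\tau\uparrow1$ and using Fatou's lemma proves (12).

For $y\in\mathbb R^S$, let $I(y)=\inf\{\mathcal E(f):0\le f\in s+\mathcal H,\ \|f\|_z^2=y_z\ \forall z\in S\}$. This function is convex, because $(x,x')\mapsto(\sqrt x-\sqrt{x'})^2$ is convex. It is lower semicontinuous, by weak compactness of balls in $\mathcal H$. By (12), the log-Laplace transform of $Y=(\bar\ell_z)_{z\in S}$ is at most the convex conjugate $I^*$. For compact convex $\Gamma$, Markov's inequality, the minimax theorem and $I^{**}=I$ give
$$-\log\mathbb P[Y\in\Gamma]\ge\sup_\lambda\min_{y\in\Gamma}\big(\langle\lambda,y\rangle-I^*(\lambda)\big)=\min_\Gamma I.$$
Exhausting unbounded intervals by compact ones yields (11).

**Step 3: fitting any $m$ cells.** Let $m=\lceil N^{d-2}/\log^2N\rceil$. Cover $[0,\infty)$ by $[T,\infty)$ and finitely many closed intervals of length at most $\varepsilon$. There are $e^{O(m\log N)}=e^{o(E)}$ ways to choose $S\subset\Lambda$ with $|S|\le m$, together with one interval for each cell of $S$. Apply (11) to those choices for which the infimum is at least $E$. Outside an event of probability $e^{-E+o(E)}$, we obtain:

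> For each $S\subset\Lambda$ with $|S|\le m$, there is $0\le f\in s+\mathcal H$ with $\mathcal E(f)\le E$ and $|T\wedge\|f\|_z-\sigma_z|\le\varepsilon$ for all $z\in S$.

Assume this from now on. For such an $f$, put $\zeta=f\wedge T-s\in\mathcal H$. Then $\mathcal E(\zeta)\le E$ and
$$|s+\bar\zeta_z-T\wedge\|f\|_z|\le2\|f-\bar f_z\|_z.$$
By the Poincaré inequality, $\sum_z\|f-\bar f_z\|_z^2\le CL^{2-d}E$.

For $\lambda\in\mathbb R^\Lambda$, let $\|\lambda\|_*=\sup\{\langle\lambda,\bar\zeta\rangle:\zeta\in\mathcal H,\ \mathcal E(\zeta)\le1\}$. This is a Hilbert norm. Each coordinate vector $\delta_z$ satisfies
$$\|\delta_z\|_*^2=L^{-2d}\sum_{x,y\in Q_z}g(x,y)\le CL^{2-d}.$$
If $\lambda$ has integer entries and $\|\lambda\|_1\le m$, we can take $S$ to be its support. The preceding bounds then give
$$\langle\lambda,\sigma-s\rangle\le\sqrt E\,\|\lambda\|_*+\varepsilon m+C\|\lambda\|_2(L^{2-d}E)^{1/2}.\tag{13}$$

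**Step 4: fitting almost all cells at once.** Let $\mathcal P=\{\lambda\in\mathbb R^\Lambda:\|\lambda\|_\infty\le1,\ \|\lambda\|_1\le m\}$ and fix $\lambda\in\mathcal P$. Let $\lambda'$ be a sum of $m$ i.i.d. vectors, each equal to $\operatorname{sign}(\lambda_z)\delta_z$ with probability $|\lambda_z|/m$ for $z\in\Lambda$, and to $0$ otherwise. Then (13) applies to $\lambda'$. Averaging over this auxiliary randomness, we have
$$\mathbf E\lambda'=\lambda,\qquad\mathbf E\|\lambda'\|_*^2\le\|\lambda\|_*^2+CmL^{2-d},\qquad\mathbf E\|\lambda'\|_2^2\le2m .$$
Since $L^{2-d}E=o(m)$, it follows that for large $n$
$$\langle\lambda,\sigma-s\rangle\le\sqrt E\,\|\lambda\|_*+2\varepsilon m\qquad\text{for all }\lambda\in\mathcal P.$$

The set $\{(\bar\zeta_z)_{z\in\Lambda}:\zeta\in\mathcal H,\ \mathcal E(\zeta)\le E\}$ is compact and convex. By the minimax theorem, there is a single $f\in s+\mathcal H$ with $\mathcal E(f)\le E$ such that $\langle\lambda,\sigma-\bar f\rangle\le2\varepsilon m$ for all $\lambda\in\mathcal P$. Thus fewer than $m$ cells have $|\sigma_z-\bar f_z|>2\varepsilon$.

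By (9), at most $CLE/\varepsilon^2$ cells have $\operatorname{osc}_{K_z}f>\varepsilon$. Together with (10), this shows that all but $o(N^{d-3/2})$ cells are $t_z$-typical for some $t_z$ with $|f-t_z|\le4\varepsilon$ on $K_z$. Replacing $\varepsilon$ by $\varepsilon/4$ proves the proposition. ∎

## 5. Cutting the profile along the cluster

This section is deterministic, and its constants do not depend on $\varepsilon$. Let $\mathcal F_n$ be the event that $|\mathcal C|\ge n$ and that $\mathcal C$ meets only cells of $\Lambda$.

**Proposition 7.** *Along a sequence $n\to\infty$, let $\varepsilon_n\to0$ and $b_n\to b<\infty$. For each $n$ take a configuration in $\mathcal F_n\cap\mathcal G_n(b_n,\varepsilon_n)$. Then $b\ge\Phi(a)$. If $b=\Phi(a)$, then $\operatorname{dist}_n\to0$.*

*Proof.* We write $\varepsilon=\varepsilon_n$ and pass to subsequences freely. Let $f$ be the profile given by $\mathcal G_n(b_n,\varepsilon)$. Let $S$ be the set of cells meeting $\mathcal C$, and put $Q_S=\bigcup_{z\in S}Q_z$. Let $A=\{\rho_n>0\}\subset\mathbb R^d$.

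*Two types of cells.* Every point of $\mathcal C$ is long. So a good cell $z\in S$ has $t_z<s_*+\varepsilon$, by (T1). If $t_z\le s_*-\varepsilon$, then (T2) shows that $\mathcal C$ meets every neighbour of $z$. Hence each good cell $z\in S$ satisfies at least one of:

* (α) all neighbours of $z$ lie in $S$;
* (β) $|t_z-s_*|\le\varepsilon$, and so $|f-s_*|\le2\varepsilon$ on $K_z$.

*The two pieces.* Define functions on $\mathbb Z^d$ by
$$v=\begin{cases}1&\text{on }Q_S,\\ 1\wedge\dfrac{|f-s|}{a-2\varepsilon}&\text{off }Q_S,\end{cases}\qquad w=\begin{cases}(s_*-2\varepsilon-f)_+\wedge\log N&\text{on }Q_S,\\0&\text{off }Q_S.\end{cases}$$
In case (β), $v=1$ and $w=0$ throughout $K_z$. On every edge that does not meet a bad cell,
$$(a-2\varepsilon)^2(\nabla v)^2+(\nabla w)^2\le(\nabla f)^2.\tag{14}$$
Indeed, $\nabla v=0$ on edges inside $Q_S$, and $\nabla w=0$ on edges outside $Q_S$. An edge leaving $Q_S$ from a good cell leaves a cell of type (β), so both gradients vanish on it.

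There are at most $CN^{d-3/2}L^d$ other edges. On these, both gradients are at most $\log N$.

*Passing to the continuum.* Interpolate $v$ and $w$ multilinearly and rescale space by $1/N$. Call the results $v_0$ and $w_0$. A partial derivative of a multilinear interpolant is a convex combination of parallel edge gradients. Separating the two kinds of edges, we can write $\nabla v_0=G_1+H_1$ and $\nabla w_0=G_2+H_2$. By Jensen's inequality and (14),
$$\frac1{2d}\Big((a-2\varepsilon)^2\|G_1\|_2^2+\|G_2\|_2^2\Big)\le b_n,\qquad\|H_i\|_1\le CN^{-1/2}L^d\log N\le N^{-1/4}.$$

The rescaled bad cells and their neighbours have volume $o(1)$. Outside them, uniformly,
$$v_0=1\ \text{ and }\ \rho_n\le\vartheta(w_0)+o(1)\ \text{ on }A,\qquad w_0=0\ \text{ off }A.\tag{15}$$
To see this, let $z\in S$ be good. In both cases (α) and (β), we have $v=1$ and $|w-(s_*-t_z)_+\wedge\log N|\le3\varepsilon$ on all neighbours of $z$. The claims on $A$ follow from (T1), since $\vartheta$ is uniformly continuous and has a limit at infinity. The claim off $A$ holds because a good cell of $S$ with a neighbour outside $S$ has type (β).

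*Removing the defects.* Let $v_1,w_1$ be the convolutions of $v_0,w_0$ with a standard mollifier at scale $\eta=1/\log N$. The convolution of $H_i$ has $L^2$ norm at most $C\eta^{-d/2}N^{-1/4}=o(1)$. Therefore
$$a^2D(v_1)+D(w_1)\le b+o(1).\tag{16}$$
Each of $v_1-v_0$ and $w_1-w_0$ is the sum of a function with $L^2$ norm $O(\eta)$ and a function with $L^1$ norm $O(\eta)$. So both differences tend to zero in measure on $\mathbb R^d$.

Choose $\delta=\delta_n\to0$ slowly enough, and put
$$\Omega=\{v_1>1-\delta\},\qquad w_2=(w_1-\delta)_+ .$$
The set $\Omega$ is open and bounded, since $v_1$ vanishes at infinity. By (15),
$$|A\setminus\Omega|\to0,\qquad|\{w_2>0\}\setminus A|\to0,\tag{17}$$
and $\rho_n\le\vartheta(w_2)+o(1)$ on $A$ outside a set of measure $o(1)$.

*Symmetrisation.* Let $\operatorname{Cap}$ denote capacity for the form $D$. The isocapacitary inequality gives
$$\kappa\big(|\Omega|/|B_1|\big)^\gamma\le\operatorname{Cap}\Omega\le(1-\delta)^{-2}D(v_1).\tag{18}$$
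Thus $|A|$ is bounded. Also $|A|\ge\int\rho_n\ge1$. We may therefore assume that $|A|\to|B_r|$ for some $r>0$. Since $|A|$ is bounded and $\rho_n\le1$,
$$\int\big(\rho_n-\vartheta(w_2)1_A\big)_+\to0,\qquad\text{so}\qquad\liminf\int_A\vartheta(w_2)\ge1.\tag{19}$$
By (17) and (18), $\liminf D(v_1)\ge\kappa r^{d-2}$.

The symmetric decreasing rearrangements $w_2^*$ vanish outside $B_{r+o(1)}$, by (17), and satisfy $D(w_2^*)\le D(w_1)$. Along a subsequence they converge weakly in $H^1$ and a.e. to some $0\le w_\circ\in H_0^1(B_r)$. Let $A^*$ be the centred ball of volume $|A|$. Since $\vartheta$ is non-decreasing, $\int_A\vartheta(w_2)\le\int_{A^*}\vartheta(w_2^*)$. So $(r,w_\circ)$ is admissible by (19). Now (16) gives
$$b\ge\kappa a^2r^{d-2}+D(w_\circ)\ge\Phi(a).$$

*The case of equality.* Suppose $b=\Phi(a)$. Then $D(v_1)\to\kappa r^{d-2}$. By (17) and (18),
$$|\Omega|\to|B_r|,\qquad\operatorname{Cap}\Omega\to\operatorname{Cap}B_r,\qquad|A\triangle\Omega|\to0.$$
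The quantitative isocapacitary inequality [DMM] states that
$$\frac{\operatorname{Cap}\Omega}{\operatorname{Cap}B}-1\ge c\,\inf_y\Big(\frac{|\Omega\triangle(y+B)|}{|B|}\Big)^2,$$
where $B$ is a ball of volume $|\Omega|$. Hence, after translations, $|A\triangle B_r|\to0$.

The translated functions $w_2$ are bounded in $H^1$. Along a subsequence they converge weakly and a.e. to some $w_\infty\ge0$, which lies in $H_0^1(B_r)$ by (17). By (16) and (19), $(r,w_\infty)$ is a minimiser. Lemma 3 gives $\int_{B_r}\vartheta(w_\infty)=1\le\int\rho_n$. Together with (19), this forces $\rho_n\to\vartheta(w_\infty)1_{B_r}$ in $L^1$. Every subsequence has a further subsequence of this kind, so $\operatorname{dist}_n\to0$. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Let $0<b<\Phi(a)$. By Proposition 7, there is $\varepsilon>0$ such that $\mathcal F_n\cap\mathcal G_n(b,\varepsilon)$ is empty for all large $n$. By (8) and Proposition 6,
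$$\mathbb P[n\le|\mathcal C|<\infty]\le e^{-N^d}+e^{-(b-o(1))N^{d-2}}.$$
Letting $b\uparrow\Phi(a)$ and using (7) proves (i).

For (ii), fix $\delta>0$. There are $b>\Phi(a)$ and $\varepsilon>0$ such that $\operatorname{dist}_n\le\delta$ on $\mathcal F_n\cap\mathcal G_n(b,\varepsilon)$ for all large $n$. Otherwise a diagonal sequence with $b_n\downarrow\Phi(a)$ and $\varepsilon_n\to0$ would contradict Proposition 7. Therefore
$$\mathbb P[n\le|\mathcal C|<\infty,\ \operatorname{dist}_n>\delta]\le e^{-N^d}+e^{-(b-o(1))N^{d-2}}.$$
By (7), this is $o(\mathbb P[n\le|\mathcal C|<\infty])$. ∎

**Proof of Corollary 2.** We use the coupling of Teixeira and Windisch [TW, Thm. 1.1]. For any $\varepsilon\in(0,1)$, with probability $1-O(M^{-d-1})$, the vacant set of the walk in a given box of side $M^{1-\varepsilon}$ lies between the restrictions of $\mathcal V^{u(1+\varepsilon)}$ and $\mathcal V^{u(1-\varepsilon)}$ to that box.

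Let $n=\lceil(\beta\log M)^{1/\gamma}\rceil$ and $\Phi_v=\Phi(\sqrt v-\sqrt{u_*})$. For $v>u_*$, let $E_x$ be the event that the cluster of $x$ in $\mathcal V^v$ has at least $n$ points. It depends only on the box of radius $n$ around $x$. By Theorem 1, $\mathbb P[E_x]=M^{-\beta\Phi_v+o(1)}$.

Suppose $\beta\Phi_u>d$. By continuity, $\beta\Phi_v>d$ for $v=u(1-\varepsilon)$ and small $\varepsilon$. The coupling and a union bound over the torus give $\mathbb P[|\mathcal C_{\max}|\ge n]\to0$.

Suppose $\beta\Phi_u<d$. Take $v=u(1+\varepsilon)$ with $\varepsilon$ so small that $\beta\Phi_v<d(1-2\varepsilon)$. In the middle half of the coupling box, choose $cM^{d(1-2\varepsilon)}$ points at mutual distance at least $M^\varepsilon$. The expected number of these points at which $E_x$ occurs tends to infinity.

For two such points $x\ne y$, let $H$ be the event that no trajectory hits both of their boxes of radius $n$. Then $\mathbb P[H]\to1$ uniformly. Let $E_x'$ and $E_y'$ be the events $E_x$ and $E_y$ evaluated after deleting all trajectories that hit both boxes. The events $E'_x,E'_y,H$ are independent, and $E_x'\cap H\subset E_x\subset E'_x$. Hence
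$$\mathbb P[E_x\cap E_y]\le\mathbb P[E_x]\,\mathbb P[E_y]/\mathbb P[H]^2 .$$
By the second moment method, some $E_x$ occurs with probability tending to one. The coupling gives $\mathbb P[|\mathcal C_{\max}|\ge n]\to1$. ∎
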